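\documentclass[10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage[unicode,hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Om}{\Omega}
\newcommand{\Ombar}{\overline{\Omega}}
\newcommand{\io}{\int_\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\bar u}
\newcommand{\vb}{\bar v}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

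\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Immediate smoothing after blow-up and non-uniqueness for smooth initial data in a Keller--Segel system with logistic terms in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the fully parabolic chemotaxis--growth model
\[
\begin{cases}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)+\kappa u-\mu u^2,\\
\tau v_t=\Delta v-v+u
\end{cases}
\]
in arbitrary smoothly bounded three-dimensional domains (with no-flux boundary conditions, $\chi,\tau>0$ and $\kappa\in\R$) and prove that for small $\mu>0$ its global weak solutions are not unique, even for smooth initial data. For a set of smooth positive data that is dense among the nonnegative pairs in $L^1\times W^{1,2}$, the classical solution blows up at a single point and has a continuum of continuations, each of which is smooth immediately after the blow-up time. The same branching occurs in the classical Keller--Segel system, where $\kappa=\mu=0$.\\
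\textbf{Math Subject Classification (MSC2020):} 35A02, 35B44, 35B60, 35B65, 35C06, 92C17
\end{abstract}

\section{Introduction}

Solutions of chemotaxis systems \cite{KS,BBTW} can pass between regular and singular states in both directions: smooth solutions may blow up \cite{win_bu}, and singular initial data may be smoothed at once \cite{lan_smoothing,win_regularized}. In this article both things happen to the same solution at the same moment, and we ask whether the state before such a singularity determines the state after it. For the system
\begin{subequations}\label{sys}
\begin{align}
u_t&=\Delta u-\chi\nabla\cdot(u\nabla v)+\kappa u-\mu u^2&&\text{in }\Om\times(0,\infty),\label{sys:u}\\
\tau v_t&=\Delta v-v+u&&\text{in }\Om\times(0,\infty),\label{sys:v}\\
&\partial_\nu u=\partial_\nu v=0&&\text{on }\partial\Om\times(0,\infty),\label{sys:b}\\
&u(\cdot,0)=u_0,\quad v(\cdot,0)=v_0&&\text{in }\Om
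\end{align}
\end{subequations}
in a bounded domain $\Om\subset\R^3$, the answer is negative (Theorem~\ref{thm:main}).

Here $u$ is the density of a population that reproduces, dies from overcrowding and moves towards higher concentrations $v$ of a signal it produces. A population does not cease to evolve when it has formed an aggregate, and one would like the model to make predictions beyond that moment. Global weak solutions are the usual candidates for such predictions. Their uniqueness is therefore a question about the model itself.

\medskip
In planar domains, every $\mu>0$ prevents blow-up \cite{OTYM}. Lankeit \cite{lan_smoothing} proved that singularities of the initial data do not survive there either: for $\tau=1$, all nonnegative $(u_0,v_0)\in L^1(\Om)\times W^{1,2}(\Om)$ give rise to global solutions that are smooth for positive times.

In higher dimensions, classical solutions are known to be global if $\mu$ is large \cite{win_log,xiang,jiang}. For arbitrary $\mu>0$, global weak solutions were constructed in \cite{lan_ev}; for generalized solutions with merely integrable data see \cite{win_damping}. In convex three-dimensional domains and for small $\kappa$, the solutions of \cite{lan_ev} are smooth after some waiting time (see \cite{TZK} for a four-dimensional result of this kind). All these solutions come from compactness arguments, which give no information on uniqueness. Blow-up in spite of quadratic degradation has been shown for parabolic--elliptic simplifications of \eqref{sys}, in dimensions five and higher \cite{fuest} and in $\R^3$ \cite{LWZ}. Those results do not address what follows the blow-up.

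For $\kappa=\mu=0$, continuation beyond blow-up has mostly been studied in the planar parabolic--elliptic case. There the solutions contain Dirac masses, and the limit problem depends on the regularization \cite{DS,LSV}. For the fully parabolic system, Zhigun \cite{zhigun} constructed global generalized supersolutions in all dimensions and voiced the expectation that these depend on the approximation, too. In $\R^2$, moreover, there can be several forward self-similar solutions of the same mass \cite{BCD}; their initial data are singular. We are not aware of any earlier example of two different weak solutions of \eqref{sys} with the same smooth initial data, with or without logistic terms.

\medskip
By a \emph{weak solution} on $[0,T_0)$ we mean a pair of nonnegative functions with
\[
u\in L^2_{loc}(\Ombar\times[0,T_0)),\quad \nabla u\in L^{4/3}_{loc}(\Ombar\times[0,T_0)),\quad
v\in L^\infty_{loc}([0,T_0);W^{1,2}(\Om))\cap L^2_{loc}([0,T_0);W^{2,2}(\Om))
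\]
such that for all $\phi\in C_c^\infty(\Ombar\times[0,T_0))$
\begin{equation}\label{weak}
\begin{split}
-\iint u\phi_t-\io u_0\phi(\cdot,0)&=-\iint(\nabla u-\chi u\nabla v)\cdot\nabla\phi+\iint(\kappa u-\mu u^2)\phi,\\
-\tau\iint v\phi_t-\tau\io v_0\phi(\cdot,0)&=-\iint\nabla v\cdot\nabla\phi+\iint(u-v)\phi.
\end{split}
\end{equation}
It is \emph{global} if $T_0=\infty$. Uniqueness fails even among solutions that are classical except at one point of space-time:

\begin{theorem}\label{thm:main}
For every $\tau>0$ there is $\mu_0>0$ with the following property. Let $\Om\subset\R^3$ be a bounded smooth domain, $x_0\in\Om$, $\chi>0$, $\kappa\in\R$ and $0\le\mu\le\mu_0\chi$. Then there are positive $u_0,v_0\in C^\infty(\Ombar)$, $T>0$, and weak solutions $(u_\lambda,v_\lambda)$, $\lambda\in[0,1]$, of \eqref{sys} on $[0,2T)$ such that:
\begin{itemize}
\item[(i)] Each $(u_\lambda,v_\lambda)$ is a smooth classical solution in $(\Ombar\times[0,2T])\setminus\{(x_0,T)\}$, and there, with some $C>0$,
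\[
\frac{C^{-1}}{|x-x_0|^2+|t-T|}\le u_\lambda(x,t)\le\frac{C}{|x-x_0|^2+|t-T|}.
\]
\item[(ii)] All of these solutions coincide for $t\le T$, whereas $(u_\lambda,v_\lambda)(\cdot,t)\ne(u_{\lambda'},v_{\lambda'})(\cdot,t)$ whenever $\lambda\neq\lambda'$ and $t\in(T,2T]$.
\item[(iii)] $(u_\lambda,v_\lambda)\in C([0,2T];L^p(\Om)\times W^{1,q}(\Om))$ for all $p\in[1,\frac32)$ and $q\in[1,3)$.
\item[(iv)] If $\mu>0$, each $(u_\lambda,v_\lambda)$ extends to a global weak solution.
\end{itemize}
For $p$ and $q$ as in (iii), the initial data with these properties are dense in the set of nonnegative pairs in $L^p(\Om)\times W^{1,q}(\Om)$.
\end{theorem}

By the results recalled above, (i) is impossible in two dimensions and for large $\mu$. Taking the state at time $T$ as a new initial datum, we see that in three dimensions immediate smoothing, as studied in \cite{lan_smoothing}, does not single out a solution.

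\begin{corollary}\label{cor}
Under the assumptions of Theorem~\ref{thm:main} there is a dense set of nonnegative data in $L^1(\Om)\times W^{1,2}(\Om)$ for each of which \eqref{sys} has, for some $T>0$, a continuum of solutions in
$C^\infty(\Ombar\times(0,T])^2\cap C([0,T];L^1(\Om)\times W^{1,2}(\Om))$.
\end{corollary}

\begin{remark}\label{rem}
The solutions in Theorem~\ref{thm:main} satisfy the balance laws for mass and free energy with equality across $t=T$ (see the end of Section~\ref{sec:proof}), so that requiring an energy inequality does not restore uniqueness. By adding variables on which nothing depends, one obtains non-uniqueness in product domains of every dimension larger than three. On the other hand, we do not compute $\mu_0$, we do not claim that branching is generic, and we do not know whether a given regularization of \eqref{sys} with fixed smooth data selects one continuation.
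\end{remark}

The proof starts from the singular steady state $(2|x|^{-2},-2\ln|x|)$ of the system without zero-order terms. Close to it we find a backward self-similar solution, which blows up, and a forward self-similar solution, which starts from the final state of the former. The second one is linearly unstable, and its growing mode vanishes at the singular time. The amplitude of this mode is the free parameter $\lambda$.

Several of these ideas come from elsewhere. Joining backward and forward self-similar solutions is familiar from supercritical semilinear heat equations \cite{GV}, and has led to multiple continuations there \cite{FM} and for the Ricci flow \cite{AK}. That instability of a forward self-similar solution causes non-uniqueness is the mechanism of Jia and \v Sver\'ak \cite{JS}. Backward self-similar profiles near the singular steady state are known for the parabolic--elliptic Keller--Segel system without source \cite{HMV,BCKSV,NWZ}; see also \cite{CRS,CZ} for the matching method and for localization of such profiles.

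Those constructions reduce the profile equation to a scalar second order equation. This is not possible if $\tau>0$, and we have neither explicit special functions nor Sturm's theory at our disposal. We obtain the nondegeneracy needed for matching from a conserved skew-symmetric form and the Paley--Wiener theorem (Subsection~\ref{sec:nondeg}), and the instability from the sign of a determinant (Lemma~\ref{lem:unstable}). In Section~\ref{sec:linear} we invert the linearized operator on both sides of the singular time by treating the blow-up point like a conical point in an elliptic problem, cf.~\cite{kondratev}. Section~\ref{sec:glue} then transfers the construction to $\Om$ by a decomposition into an inner and an outer part, in the spirit of \cite{ABC}.

\medskip
\textbf{Notation.} Replacing $(u,v,\mu)$ by $(\chi u,\chi v,\mu/\chi)$, we assume $\chi=1$ from now on. The number $\tau>0$ is fixed. Radial functions on $\R^3$ are identified with functions of the radius $r$, and a dot stands for $r\frac{\mathrm d}{\mathrm dr}$. The letter $C$ denotes constants that may change from line to line, whereas the $c_i$ keep their value within one proof.

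\section{Self-similar profiles close to the singular steady state}\label{sec:profiles}

Near a blow-up point, $\kappa u$ and $-v$ are of lower order, but $\mu u^2$ is not. We therefore begin with
\begin{equation}\label{scaleinv}
u_t=\Delta u-\nabla\cdot(u\nabla v)-\mu u^2,\qquad \tau v_t=\Delta v+u
\end{equation}
in $\R^3$ and look for solutions of the form
\begin{equation}\label{ansatz}
u=\frac1{|t|}U(r),\qquad v=V(r)-k\ln|t|,\qquad r=\frac{|x|}{\sqrt{|t|}},
\end{equation}
with a constant $k$. Setting $\sigma=1$ for $t<0$ and $\sigma=-1$ for $t>0$, we are led to
\begin{equation}\label{profile}
\Delta U-\nabla\cdot(U\nabla V)-\mu U^2=\sigma\Big(U+\frac r2U'\Big),\qquad
\Delta V+U=\sigma\tau\Big(k+\frac r2V'\Big).
\end{equation}
A solution is called \emph{regular} if it is smooth at the origin of $\R^3$. Banach's fixed point theorem, applied to the integrated equations, gives exactly one regular solution near $r=0$ for each value of $U(0)$, up to an additive constant in $V$. On compact intervals of existence it depends analytically on $U(0)$, $k$, $\mu$ and $\sigma$, all of which may be arbitrary complex numbers here.

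In the scaling invariant variables $P=r^2U$, $G=-rV'$ and $J=r^3(U'-UV')$, system \eqref{profile} reads
\begin{equation}\label{ode}
\dot P=P(2-G)+J,\qquad
\dot G=P-G+\frac{\sigma\tau}2r^2(G-2k),\qquad
\dot J=J+\frac\sigma2r^2\dot P+\mu P^2 .
\end{equation}
We put $Z=(P-2,G-2,J,k-1)$. If $\mu=0$, the singular steady state corresponds to $Z\equiv0$, and \eqref{ode} becomes
\begin{equation}\label{Zeq}
\dot Z=(A_0+\sigma r^2A_1)Z-Z_1Z_2\,\big(1,0,\tfrac\sigma2r^2,0\big)
\end{equation}
with constant matrices $A_0,A_1$. Written out for $Y=(p,g,j,\gamma)$, the linear part of this equation is
\begin{equation}\label{lin}
\dot p=j-2g,\qquad \dot g=p-g+\frac{\sigma\tau}2r^2(g-2\gamma),\qquad \dot j=j+\frac\sigma2r^2(j-2g),\qquad\dot\gamma=0 .
\end{equation}
Let $\omega=\frac{\sqrt7}2$ and $\alpha=-\frac12+i\omega$, so that $\alpha(\alpha+1)=-2$. The set of eigenvalues of $A_0$ is $\cI=\{\alpha,\bar\alpha,0,1\}$, with eigenvectors
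\[
e_\alpha=(\alpha+1,1,0,0),\qquad e_{\bar\alpha}=\overline{e_\alpha},\qquad e_0=(0,0,0,1),\qquad e_1=(2,1,4,0).
\]
No two eigenvalues differ by an even integer. Hence \eqref{lin} has a basis of solutions
\begin{equation}\label{frob}
Y_\beta=(p_\beta,g_\beta,j_\beta,\gamma_\beta)=r^\beta\big(e_\beta+O(r^2)\big),\qquad\beta\in\cI,
\end{equation}
in which the bracket is an everywhere convergent power series in $r^2$. These solutions depend on $\sigma$.

\subsection{Regular solutions with large central density}

\begin{lemma}\label{lem:inner}
Let $\mu=0$, $\sigma\in\{\pm1\}$ and $r_0>0$. For $n\in\mathbb N$ and $\theta,\gamma\in\R$ set $\eps=e^{-(\theta+2\pi n)/\omega}$, and let $Z_n(\cdot\,;\theta,\gamma)$ belong to the regular solution with
\begin{equation}\label{param}
U(0)=\eps^{-2},\qquad k=1+\gamma\eps^{1/2}.
\end{equation}
For $(\theta,\gamma)$ in any compact set and all large $n$, this solution exists and satisfies $U>0$ on $[0,r_0]$. There is $a\in\Cx\setminus\{0\}$ such that, as functions of $(\theta,\gamma)$,
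\[
\eps^{-1/2}Z_n(r_0;\theta,\gamma)\to 2\re\big(ae^{i\theta}Y_\alpha(r_0)\big)+\gamma Y_0(r_0)\qquad\text{in }C^1_{loc}(\R^2)\text{ as }n\to\infty.
\]
\end{lemma}

\begin{proof}
First consider \eqref{profile} with $\sigma=\mu=0$ and $U(0)=1$. Then $J\equiv0$ and $U>0$, and $(P,G)$ solves Emden's system $\dot P=P(2-G)$, $\dot G=P-G$, which is autonomous in $\ln r$. Since
\[
r\frac{\mathrm d}{\mathrm dr}\Big(P-2\ln P+\frac12(G-2)^2\Big)=-(G-2)^2,
\]
LaSalle's principle gives $(P,G)\to(2,2)$ as $r\to\infty$. Let $Z_*=(P-2,G-2,0,0)$. Its coordinate $z$ in the direction of $e_\alpha$ never vanishes and satisfies $\dot z/z=\alpha+O(|z|)$. Thus $z$ decays like a power of $r$, and integration shows that $r^{-\alpha}z$ has a limit $a\neq0$, with
\begin{equation}\label{emden}
Z_*(r)=ar^\alpha e_\alpha+\bar ar^{\bar\alpha}e_{\bar\alpha}+O(|r|^{-1})\qquad\text{as }|r|\to\infty .
\end{equation}
As a bounded orbit of a polynomial vector field, $Z_*$ extends holomorphically to a sector $|\arg r|\le c_1$. Expansion \eqref{emden} persists there, because the flow over an imaginary time $is$, $|s|\le c_1$, has the form $Z\mapsto e^{isA_0}Z+O(|Z|^2)$.

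We return to $\sigma=\pm1$ and let $(\theta,\gamma)$ range over a compact subset of $\{|\im\theta|<\omega c_1\}\times\Cx$. Powers of $\eps$ are defined by means of its exponent, so that $\eps^{-\alpha}=\eps^{1/2}e^{i\theta}$ and $\eps^{-\bar\alpha}=\eps^{1/2}e^{-i\theta}$. Let $L>1$ be large and $r_1=L|\eps|$. The functions $|\eps|^2U(|\eps|\,\cdot)$ and $V(|\eps|\,\cdot)$ solve \eqref{profile} with $\sigma$ replaced by $\sigma|\eps|^2$. By smooth dependence on this parameter, $Z=Z_n$ exists on $(0,r_1]$ for large $n$, and
\begin{equation}\label{atr1}
Z(r_1)=Z_*(r_1/\eps)+\gamma\eps^{1/2}e_0+O_L(|\eps|^2).
\end{equation}
For real parameters we also obtain $U>0$ on $[0,r_1]$.

For $r\ge r_1$ write $Z=\sum_{\beta\in\cI}a_\beta(r)Y_\beta(r)$. On $(0,r_0]$ the basis dual to \eqref{frob} has the form $r^{-\beta}(e_\beta^*+O(r^2))$, where $(e_\beta^*)$ is dual to $(e_\beta)$; in particular $e_1^*=(0,0,\frac14,0)$. The fourth component shows that $a_0\equiv\gamma\eps^{1/2}$. From \eqref{emden} and \eqref{atr1} we get
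\[
|a_\alpha(r_1)-a\eps^{-\alpha}|+|a_{\bar\alpha}(r_1)-\bar a\eps^{-\bar\alpha}|\le CL^{-1/2}|\eps|^{1/2}+O_L(|\eps|),\qquad a_1(r_1)=O_L(|\eps|),
\]
and from \eqref{Zeq}, whose nonlinearity carries a factor $r^2$ in its third component,
\[
|\dot a_\alpha|+|\dot a_{\bar\alpha}|\le Cr^{1/2}|Z|^2,\qquad|\dot a_1|\le Cr|Z|^2 .
\]
Consequently, as long as $r\le r_0$ and $|Z|\le c_2(|\eps|/r)^{1/2}$,
\begin{equation}\label{coefferr}
|a_\alpha-a\eps^{-\alpha}|+|a_{\bar\alpha}-\bar a\eps^{-\bar\alpha}|+|a_1|
\le C(1+c_2^2)\Big(L^{-1/2}|\eps|^{1/2}+|\eps|\ln\frac{r_0}{|\eps|}\Big)+O_L(|\eps|),
\end{equation}
with $C$ independent of $L$, $n$ and $c_2$. If the right-hand side is at most $|\eps|^{1/2}$, then $|Z|\le c_3(|\eps|/r)^{1/2}$, where $c_3$ is independent of $L$, $n$ and $c_2$ as well. We choose $c_2=2c_3$, then $L$ large, and then $n$ large. By continuity, the solution exists up to $r_0$ and obeys \eqref{coefferr}. Moreover $|P-2|\le c_3L^{-1/2}<1$ on $[r_1,r_0]$.

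Since $L$ can be taken arbitrarily large, $\eps^{-1/2}Z_n(r_0)$ converges to $ae^{i\theta}Y_\alpha(r_0)+\bar ae^{-i\theta}Y_{\bar\alpha}(r_0)+\gamma Y_0(r_0)$, locally uniformly in the complex parameters. Cauchy's estimates yield convergence of the derivatives.
\end{proof}

\subsection{Behaviour at infinity}

For \eqref{ansatz} to have a limit as $t\to0$, we will require that with some $P_\infty>0$
\begin{equation}\label{far}
|P-P_\infty|+|\dot P|+|G-2k|=O(r^{-2})\qquad\text{as }r\to\infty .
\end{equation}
The corresponding condition for solutions of \eqref{lin} is
\begin{equation}\label{farlin}
|\dot p|+|g-2\gamma|=O(r^{-1})\qquad\text{as }r\to\infty;
\end{equation}
it implies that $p(\infty)=\lim_{r\to\infty}p(r)$ exists. Near the singular steady state, \eqref{far} is automatic if $\sigma=-1$ and amounts to two scalar conditions if $\sigma=1$.

\begin{lemma}\label{lem:outer}
There are $r_0>0$, a neighbourhood $\mathcal O$ of $0$ in $\R^4\times\R$ and smooth maps $\cH\colon\mathcal O\to\R^2$ and $\cP_{\pm1}\colon\mathcal O\to\R$ with $\cH(0)=0$ and $\cP_{\pm1}(0)=2$ such that the following holds. Let $(Z(r_0),\mu)\in\mathcal O$ and, if $\sigma=1$, assume $\cH(Z(r_0),\mu)=0$. Then the solution of \eqref{ode} exists on $[r_0,\infty)$ and satisfies $P\ge1$ there, as well as \eqref{far} with $P_\infty=\cP_\sigma(Z(r_0),\mu)$. Furthermore:
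\begin{itemize}
\item[(a)] Let $\sigma=1$. Then $D_Z\cH(0)$ is onto, and a solution $Y$ of \eqref{lin} satisfies \eqref{farlin} if and only if $D_Z\cH(0)Y(r_0)=0$.
\item[(b)] Let $\sigma=-1$. Then $P\in L^\infty((r_0,\infty))$ depends smoothly on $(Z(r_0),\mu)$. Every solution $Y$ of \eqref{lin} satisfies \eqref{farlin}, and $D_Z\cP_{-1}(0)Y(r_0)=p(\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
We replace $(J,G)$ by $X=(X_1,X_2)=(\dot P,G-2k)$ and $r$ by $\xi=r^2/4$. Then \eqref{ode} is equivalent to
\[
P_\xi=\frac{X_1}{2\xi},\qquad X_\xi=\sigma MX+h,\qquad M=\begin{pmatrix}1&-2\tau\\0&\tau\end{pmatrix},
\]
where, with $G=X_2+2k$,
\[
h=\frac1{2\xi}\begin{pmatrix}X_1(3-G)-P(P+2-2G)+\mu P^2\\P-G\end{pmatrix}-\sigma\tau\begin{pmatrix}(P-2)X_2\\0\end{pmatrix}.
\]
On $[\xi_0,\infty)$, where $\xi_0=r_0^2/4\geq1$, we consider the integral equations
\begin{align}
P&=P_\infty-\int_\xi^\infty\frac{X_1}{2s}\,ds,& X&=-\int_\xi^\infty e^{(\xi-s)M}h\,ds&&(\sigma=1),\label{int+}\\
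P&=P(\xi_0)+\int_{\xi_0}^\xi\frac{X_1}{2s}\,ds,& X&=e^{(\xi_0-\xi)M}X(\xi_0)+\int_{\xi_0}^\xi e^{(s-\xi)M}h\,ds&&(\sigma=-1)\label{int-}
\end{align}
in the Banach space of continuous $(P,X)$ with norm $\sup(|P|+\xi^{1/2}|X|)$. The eigenvalues of $M$ are positive. Therefore the right-hand sides are continuous polynomial maps of $(P,X)$ and of the parameters, which are $(P_\infty,k,\mu)$ in \eqref{int+} and $(P(\xi_0),X(\xi_0),k,\mu)$ in \eqref{int-}. At the singular steady state, where $P\equiv2$, $X\equiv0$, $k=1$ and $\mu=0$, their derivative with respect to $(P,X)$ has norm at most $C\xi_0^{-1/2}$, since the last term in $h$ does not contribute to it.

We fix $\xi_0$ so large that this norm is less than $1$. The implicit function theorem then provides solutions which depend smoothly on the parameters. Their derivatives with respect to the parameters are the unique solutions of the linearized integral equations. As $M$ is triangular, the equations show first that $X_2=O(\xi^{-1})$ and then that $X_1=O(\xi^{-1})$. This proves \eqref{far}, and all assertions for $\sigma=-1$.

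For $\sigma=1$, denote the value of $Z(r_0)$ thus obtained by $\Xi(P_\infty,k,\mu)$. A solution of \eqref{lin} satisfies \eqref{farlin} exactly if it lies in our Banach space and solves the linearization of \eqref{int+} with parameters $(p(\infty),\gamma,0)$. Hence $D_{(P_\infty,k)}\Xi(2,1,0)$ is injective, and its range consists of the values $Y(r_0)$ of the real solutions with \eqref{farlin}. Let $E'\cong\R^2$ be a complement of this range. By the inverse function theorem, every $(Z,\mu)$ near $0$ has a unique local representation $Z=\Xi(P_\infty,k,\mu)+e$ with $e\in E'$. We set $\cH(Z,\mu)=e$ and $\cP_1(Z,\mu)=P_\infty$.
\end{proof}

\subsection{Nondegeneracy: Connecting the origin to infinity}\label{sec:nondeg}

We need to know how the solutions $Y_\beta$, which are defined by their behaviour at $r=0$, behave at infinity. To this end we return to the time-dependent problem. In this subsection $x>0$ denotes the radial variable. Inserting $u=2x^{-2}(1+\phi)$ and $v=-2\ln x+\psi$ into \eqref{scaleinv} with $\mu=0$ and linearizing, we find
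\begin{equation}\label{linpde}
\phi_t=(\phi-\psi)_{xx},\qquad\tau\psi_t=\psi_{xx}+\frac2x\psi_x+\frac2{x^2}\phi .
\end{equation}
Each solution $Y$ of \eqref{lin} yields the solution
\begin{equation}\label{Ytopde}
\phi=\tfrac12p(r),\qquad\psi=\psi_0(r)-\gamma\ln|t|,\qquad\text{where }\dot\psi_0=-g,\quad r=x/\sqrt{|t|},
\end{equation}
of \eqref{linpde}. More accessible are the solutions $e^tW(x)$, for which $W=(\phi,\psi)$ has to satisfy
\begin{equation}\label{sep}
\phi=(\phi-\psi)'',\qquad\tau\psi=\psi''+\frac2x\psi'+\frac2{x^2}\phi .
\end{equation}
At $x=0$ the exponents of \eqref{sep} are again those in $\cI$, and there is a basis of complex solutions
\[
W_\beta=x^\beta\big(d_\beta+O(x^2)\big),\qquad d_\beta=\big(-\tfrac12\beta(\beta+1),1\big),\qquad\beta\in\cI,
\]
with entire power series in $x^2$ in the brackets. As $x\to\infty$, the matrix of the first order system for $(W,W')$ tends to a matrix with eigenvalues $\pm1$ and $\pm\sqrt\tau$. Exponential dichotomies persist under such perturbations \cite[Lecture~4]{coppel}. Thus the space $\cD$ of solutions that are bounded at infinity has dimension two, and its elements decay exponentially together with their derivatives. (By \eqref{sep} and interpolation, $W'$ is bounded at infinity whenever $W$ is.)

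\begin{lemma}\label{lem:sep}
The space $\cD$ does not contain $W_0$, nor $W_\alpha+bW_0$ for any $b\in\Cx$. It contains an element whose coefficient of $W_1$ is nonzero.
\end{lemma}

\begin{proof}
The function $W_0$ is even and entire. It is of exponential type, because the coefficients of \eqref{sep} are bounded for complex $|x|\ge1$. Suppose that $W_0\in\cD$. Then the Fourier transform of $W_0|_\R$ has compact support by the Paley--Wiener theorem, and it is real analytic by the exponential decay. So $W_0\equiv0$, which contradicts $W_0(0)=(0,1)$.

With $\eta=\phi-\psi$, \eqref{sep} takes the form $\eta''=\eta+\psi$, $(x^2\psi')'=\tau x^2\psi-2(\eta+\psi)$. Differentiation shows that for any two solutions
\[
[W,\tilde W]=x^2(\psi'\tilde\psi-\psi\tilde\psi')-2(\eta'\tilde\eta-\eta\tilde\eta')
\]
does not depend on $x$. Letting $x\to\infty$, we see that this skew-symmetric form vanishes on $\cD\times\cD$. On the other hand, $[W_\beta,W_{\beta'}]$ is $x^{\beta+\beta'-1}$ times a power series in $x^2$. Being constant, it vanishes unless $\{\beta,\beta'\}$ is $\{\alpha,\bar\alpha\}$ or $\{0,1\}$, and letting $x\to0$ we find
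\[
[W_\alpha,W_{\bar\alpha}]=2i\omega,\qquad[W_0,W_1]=4.
\]
If $W=W_\alpha+bW_0$, then $[W,\overline W]=2i\omega\ne0$. As $\cD$ is invariant under conjugation, $W\notin\cD$. Finally, the form is nondegenerate, so that the two-dimensional space $\cD$ equals its own orthogonal complement. If no element of $\cD$ involved $W_1$, this complement would contain $W_0$, which we have excluded.
\end{proof}

Two Laplace transforms carry this information over to \eqref{lin}.

\begin{lemma}\label{lem:nondeg}
(a) Let $\sigma=1$. Then $Y_0$ does not satisfy \eqref{farlin}, and there is a solution of \eqref{lin} with \eqref{farlin} whose coefficient of $Y_1$ is nonzero.\\
(b) Let $\sigma=-1$. Then $p_\alpha(\infty)\neq0$.
\end{lemma}

\begin{proof}
(a) The functions $F$ for which $|t|^{-1}F(x/\sqrt{|t|})$ solves \eqref{linpde} for $t<0$ form a four-dimensional space. Differentiating \eqref{Ytopde} in time, we see that this space contains $F_Y=(\frac14\dot p,\gamma-\frac12g)$ for every solution $Y$ of \eqref{lin}. By \eqref{frob},
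\[
F_{Y_\beta}=n_\beta r^\beta\big(d_\beta+O(r^2)\big),\qquad n_0=1,\quad n_\alpha=n_{\bar\alpha}=n_1=-\tfrac12,
\]
so these four functions are a basis.

Let $W=\sum b_\beta W_\beta\in\cD$. For each $s>0$, $e^{st}W(\sqrt s\,x)$ solves \eqref{linpde}. Integrating over $s$, we conclude that
\[
F(r)=\int_0^\infty e^{-s}W(\sqrt s\,r)\,ds
\]
belongs to the space above. Since $|W(x)-\sum b_\beta x^\beta d_\beta|\le Cx^{3/2}$ for all $x>0$, we have $F=\sum b_\beta\Gamma(1+\frac\beta2)r^\beta d_\beta+O(r^{3/2})$. Comparing coefficients at $r=0$ gives $F=F_Y$ with
\[
Y=\sum_{\beta\in\cI}\frac{\Gamma(1+\beta/2)}{n_\beta}\,b_\beta Y_\beta .
\]
Moreover $|F(r)|\le r^{-2}\int_0^\infty|W(\sqrt s)|\,ds$, and thus $Y$ satisfies \eqref{farlin}. The map $W\mapsto Y$ is diagonal with nonzero entries. By Lemma~\ref{lem:outer}(a) the solutions with \eqref{farlin} form a two-dimensional space, which hence is the image of $\cD$. Now (a) follows from Lemma~\ref{lem:sep}.

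(b) Suppose that $p_\alpha(\infty)=0$. Because $\gamma_\alpha=0$, Lemma~\ref{lem:outer}(b) allows us to define
\[
F(r)=\Big(\frac12p_\alpha(r),\ \int_r^\infty g_\alpha(s)\frac{ds}s\Big),
\]
and $F(r)\to0$ as $r\to\infty$. By \eqref{frob} there is $b\in\Cx$ such that $|F(r)+\frac1\alpha r^\alpha d_\alpha-bd_0|\le Cr^{3/2}$ for all $r>0$. According to \eqref{Ytopde}, $F(x/\sqrt t)$ solves \eqref{linpde} for $t>0$, and it tends to zero locally uniformly in $x>0$ as $t\searrow0$. Therefore
\[
W(x)=\int_0^\infty e^{-t}F(x/\sqrt t)\,dt
\]
solves \eqref{sep} in the sense of distributions, hence classically. It is bounded at infinity, since $|F(r)|\le C(1+r^{-1/2})$. As $\int_0^\infty e^{-t}t^{-3/4}dt<\infty$, the expansion of $F$ can be integrated, and we obtain $W=-\frac1\alpha\Gamma(1-\frac\alpha2)W_\alpha+bW_0$. This contradicts Lemma~\ref{lem:sep}.
\end{proof}

\section{A self-similar solution passing through blow-up. Instability}\label{sec:passing}

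A regular solution of \eqref{profile} on $[0,\infty)$ with $U>0$ and \eqref{far} will be called a \emph{shrinker} if $\sigma=1$ and an \emph{expander} if $\sigma=-1$. We call $(P_\infty,k)$ its \emph{far field}. We first construct expanders for all far fields near $(2,1)$, and afterwards a shrinker whose far field is among these.

\begin{lemma}\label{lem:expander}
There is $\eta_0\in(0,1)$ such that whenever $|A-2|+|k-1|+|\mu|<\eta_0$, there is an expander with far field $(A,k)$ which satisfies $(Z(r_0),\mu)\in\mathcal O$ and
\begin{equation}\label{slope}
\frac{\partial P_\infty}{\partial U(0)}<0 ,
\end{equation}
the derivative being taken along regular solutions with $k$ and $\mu$ fixed.
\end{lemma}

\begin{proof}
By Lemmata~\ref{lem:inner} and \ref{lem:outer}(b),
\[
\eps^{-1/2}\big(\cP_{-1}(Z_n(r_0;\theta,0),0)-2\big)\to2\re\big(a\,p_\alpha(\infty)e^{i\theta}\big)\qquad\text{in }C^1_{loc}(\R).
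\]
By Lemma~\ref{lem:nondeg}(b) the limit has a zero at which its derivative is negative. The same is then true of the left-hand side for some large $n$. Since $U(0)$ has a positive derivative with respect to $\theta$, this proves the claim for $(A,k,\mu)=(2,1,0)$. For nearby parameters we apply the implicit function theorem to the equation $P_\infty=A$ for $U(0)$. Both \eqref{slope} and the positivity of $U$ on $[0,r_0]$ are open conditions.
\end{proof}

\begin{lemma}\label{lem:shrinker}
There is $\mu_0>0$ such that for every $\mu\in[0,\mu_0]$ there is a shrinker whose far field $(A,k)$ satisfies $|A-2|+|k-1|+\mu<\eta_0$.
\end{lemma}

\begin{proof}
For solutions of \eqref{lin} with $\sigma=1$ let $\Pi Y=D_Z\cH(0)Y(r_0)$. By Lemmata~\ref{lem:outer}(a) and \ref{lem:nondeg}(a), $\Pi Y_0\neq0$, and $\Pi$ remains onto when restricted to the span of $Y_0$, $\re Y_\alpha$ and $\im Y_\alpha$. After a linear change of coordinates in $\R^2$ we may therefore assume that $\Pi Y_0=(0,1)$ and $a\Pi Y_\alpha=(c_1,c_2)\in\Cx^2$ with $c_1\ne0$. Lemma~\ref{lem:inner} shows that
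\[
\eps^{-1/2}\cH(Z_n(r_0;\theta,\gamma),0)\to\big(2\re(c_1e^{i\theta}),\ \gamma+2\re(c_2e^{i\theta})\big)
\]
locally uniformly. Choose $\theta_1$ with $c_1e^{i\theta_1}>0$, let $\gamma_1=2|c_2|+1$, and consider the rectangle $[\theta_1,\theta_1+\pi]\times[-\gamma_1,\gamma_1]$. The first component of the limit has strictly opposite signs on the sides $\theta=\theta_1$ and $\theta=\theta_1+\pi$, and the second one on the sides $\gamma=\pm\gamma_1$.

We fix $n$ so large that $\cH(Z_n(r_0;\cdot),0)$ has these signs too, and that $|\cP_1(Z_n(r_0;\cdot),0)-2|+|k-1|<\eta_0/2$ on the rectangle. By continuous dependence, the regular solutions with \eqref{param} retain these properties, and positivity on $[0,r_0]$, for all $\mu$ in some interval $[0,\mu_0]$ with $0<\mu_0<\eta_0/2$. For each such $\mu$ the Poincar\'e--Miranda theorem gives a point of the rectangle at which $\cH(Z(r_0),\mu)=0$. Lemma~\ref{lem:outer} completes the proof.
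\end{proof}

The purpose of \eqref{slope} is to produce a growing mode.

\begin{lemma}\label{lem:unstable}
Let $(U,V)$ be an expander from Lemma~\ref{lem:expander}. There are $\Lambda>0$ and smooth real radial functions $\Phi\not\equiv0$ and $\Psi$ on $\R^3$ which, together with their gradients, decay faster than any power of $r$ and solve
\begin{equation}\label{eigen}
\begin{split}
\Delta\Phi+\frac r2\Phi'+(1-\Lambda)\Phi&=\vartheta\big(\nabla\cdot(U\nabla\Psi+\Phi\nabla V)+2\mu U\Phi\big),\\
\Delta\Psi+\frac{\tau r}2\Psi'-\tau\Lambda\Psi&=-\vartheta\Phi
\end{split}
\end{equation}
with $\vartheta=1$.
\end{lemma}

\begin{proof}
We consider \eqref{eigen} for all $\Lambda\ge0$ and $\vartheta\in[0,1]$. Its regular radial solutions are parametrized by $(\Phi(0),\Psi(0))\in\R^2$. By \eqref{far} and \eqref{ode}, the functions $r^2(P-P_\infty)$, $\dot P$, $G$ and $\dot G$ are bounded on $[1,\infty)$. Hence $f=(r^{2-2\Lambda}\Phi,\,r^{-2\Lambda}\Psi)$ solves
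\[
\ddot f+\frac{r^2}2M_\vartheta\dot f=B_1f+B_2\dot f,\qquad M_\vartheta=\begin{pmatrix}1&\vartheta\tau P_\infty\\0&\tau\end{pmatrix},
\]
where the matrices $B_1,B_2$ are polynomials in $(\Lambda,\vartheta)$ whose coefficients are bounded functions of $r\geq1$. With $X=\dot f$ and $\xi=r^2/4$, this means
\begin{equation}\label{fX}
f_\xi=\frac X{2\xi},\qquad X_\xi=-M_\vartheta X+\frac{B_1f+B_2X}{2\xi}.
\end{equation}
As for \eqref{int-}, the associated integral equation on $[\xi_1,\infty)$ is a contraction in the norm $\sup(|f|+\xi^{1/2}|X|)$ if $\xi_1$ is large, uniformly for bounded $\Lambda$. So $f(\infty)$ exists, and the matrix
\[
E(\Lambda,\vartheta)\colon(\Phi(0),\Psi(0))\mapsto f(\infty)
\]
depends continuously on $(\Lambda,\vartheta)$. If $f(\infty)=0$, then \eqref{fX} improves any bound $|f|+|X|=O(\xi^{-m})$, $m\ge0$, first to $X=O(\xi^{-m-1})$ and then to $f=O(\xi^{-m-1})$. Elements of the kernel of $E$ thus give rapidly decaying solutions.

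Testing \eqref{eigen} with such a solution and using that $U$ and $\nabla V$ are bounded, we obtain, with norms in $L^2(\R^3)$,
\begin{align*}
\|\nabla\Psi\|^2+\tau\big(\Lambda+\tfrac34\big)\|\Psi\|^2&\le\|\Phi\|\,\|\Psi\|,\\
\|\nabla\Phi\|^2+\big(\Lambda-\tfrac14\big)\|\Phi\|^2&\le\|\nabla\Phi\|^2+C\big(\|\nabla\Psi\|^2+\|\Phi\|^2\big).
\end{align*}
The first inequality shows that $\|\nabla\Psi\|^2\le\frac1{3\tau}\|\Phi\|^2$, and that $\Phi\equiv0$ forces $\Psi\equiv0$. By the second, there is $\Lambda_1>1$ such that $E(\Lambda_1,\vartheta)$ is invertible for all $\vartheta\in[0,1]$.

For $(\Lambda,\vartheta)=(\Lambda_1,0)$ the equations decouple, and solutions that are positive at $r=0$ are increasing. So $E(\Lambda_1,0)$ is diagonal with nonnegative entries. It follows that $\det E(\Lambda_1,0)>0$ and then that $\det E(\Lambda_1,1)>0$.

For $(\Lambda,\vartheta)=(0,1)$, \eqref{eigen} is the linearization of \eqref{profile}. One solution is $(\Phi,\Psi)\equiv(0,1)$. Another is the derivative of $(U,V)$ with respect to $U(0)$ at fixed $V(0)$. By Lemma~\ref{lem:outer}(b), therefore,
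\[
E(0,1)=\begin{pmatrix}\partial P_\infty/\partial U(0)&0\\ *&1\end{pmatrix},
\]
and $\det E(0,1)<0$ by \eqref{slope}. Hence $E(\Lambda,1)$ has a nontrivial kernel for some $\Lambda\in(0,\Lambda_1)$.
\end{proof}

From now on we fix $\mu\in[0,\mu_0]$; note that $\mu_0$ depends on $\tau$ only. We take the shrinker from Lemma~\ref{lem:shrinker}, the expander from Lemma~\ref{lem:expander} with the same far field $(A,k)$, and $\Lambda,\Phi,\Psi$ from Lemma~\ref{lem:unstable}. For $z=(x,t)\in\R^4$ let
\[
\rho=\rho(z)=(|x|^4+t^2)^{1/4}.
\]
This function satisfies the triangle inequality. Homogeneity will always refer to the dilations $(x,t)\mapsto(lx,l^2t)$, $l>0$.

\begin{lemma}\label{lem:bar}
There is a distributional solution $(\ub,\vb)$ of \eqref{scaleinv} in $\R^4\setminus\{0\}$ which is given by \eqref{ansatz} with the shrinker for $t<0$ and with the expander for $t>0$. On $\R^4\setminus\{0\}$, the functions $\rho^2\ub$, $\rho\nabla\vb$ and $\vb+2k\ln\rho$ are continuous and homogeneous of degree $0$, and $\ub$ is positive.
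\end{lemma}

\begin{proof}
By \eqref{far} we can choose the additive constant in each of the two profiles so that $V=-2k\ln r+O(r^{-2})$. Then, as $t\to0$ from either side,
\[
\ub=\frac{P(r)}{|x|^2}\to\frac A{|x|^2},\qquad\vb\to-2k\ln|x|,\qquad\nabla\vb=-G(r)\frac x{|x|^2}\to-2k\frac x{|x|^2},
\]
locally uniformly in $x\neq0$. Since there is no jump at $t=0$, the two classical solutions combine to a distributional one. The remaining statements follow from \eqref{ansatz}.
\end{proof}

\section{The linearized problem across \texorpdfstring{$t=0$}{t=0}}\label{sec:linear}

Our corrections will be smaller than $(\ub,\vb)$ by a factor $\rho^\delta$. For $\delta\in(0,1)$ let $\cX_\delta$ and $\cY_\delta$ be the Banach spaces of measurable triples $w=(\varphi,\psi,b)$ and $S=(f,F,g)$ on $\R^4$, where $b$ and $F$ have values in $\R^3$, with finite norms
\[
\|w\|_{\cX_\delta}=\big\|\rho^{-\delta}(\rho^2|\varphi|+|\psi|+\rho|b|)\big\|_{L^\infty},\qquad
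\|S\|_{\cY_\delta}=\big\|\rho^{-\delta}(\rho^4|f|+\rho^3|F|+\rho^2|g|)\big\|_{L^\infty}.
\]
Let $\cE_\tau$ be the forward fundamental solution of $\tau\partial_t-\Delta$. It is smooth away from the origin, homogeneous of degree $-3$, and zero for $t<0$. We define $\cG S=(\varphi,\psi,b)$ by
\[
\varphi=\cE_1*f-\sum_{i=1}^3\partial_i\cE_1*F_i,\qquad
\psi(z)=\int_{\R^4}\big(\cE_\tau(z-z')-\cE_\tau(-z')\big)g(z')\,dz',\qquad b=\nabla\cE_\tau*g .
\]
We write $\one_\pm$ for the indicator function of $\{\pm t>0\}$, and call a map \emph{causal} if the values of its image for $t<0$ depend only on the values of its argument for $t<0$.

\begin{lemma}\label{lem:G}
For $\delta\in(0,1)$, $\cG\colon\cY_\delta\to\cX_\delta$ is bounded and causal, and in the sense of distributions
\begin{equation}\label{heat}
\varphi_t-\Delta\varphi=f-\nabla\cdot F,\qquad\tau\psi_t-\Delta\psi=g,\qquad b=\nabla\psi .
\end{equation}
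\end{lemma}

\begin{proof}
The measure of $\{\rho<l\}$ is proportional to $l^5$. Therefore
\[
\int_{\R^4}\rho(z-z')^{-m_1}\rho(z')^{-m_2}\,dz'\le C\rho(z)^{5-m_1-m_2}\qquad\text{if }m_1,m_2<5<m_1+m_2 .
\]
With $(m_1,m_2)=(3,4-\delta)$, $(4,3-\delta)$ and $(4,2-\delta)$, this bounds $\varphi$ and $b$. The kernel defining $\psi$ is bounded by $C\rho(z-z')^{-3}+C\rho(z')^{-3}$ where $\rho(z')\le2\rho(z)$, and by $C\rho(z)\rho(z')^{-4}$ elsewhere. Since $0<\delta<1$, its modulus integrates against $\rho(z')^{\delta-2}$ to at most $C\rho(z)^\delta$. Fubini's theorem gives \eqref{heat}. All kernels vanish if $t<0<t'$, so that $\cG$ is causal.
\end{proof}

\begin{lemma}\label{lem:small}
Let $\delta\in(0,\frac12)$. There are numbers $\ell(T)$ with $\ell(T)\to0$ as $T\searrow0$ such that $\|\cG S\|_{\cX_\delta}\le\ell(T)\|S\|_{\cY_{2\delta}}$ for all $T\in(0,\frac12)$ and all $S\in\cY_{2\delta}$ vanishing outside $B_1\times(-2T,2T)$.
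\end{lemma}

\begin{proof}
Let $\|S\|_{\cY_{2\delta}}\le1$ and $\eta>0$. The part of $S$ in $\{\rho<\eta\}$ has norm at most $\eta^\delta$ in $\cY_\delta$ and contributes at most $C\eta^\delta$. The remaining part $S'$ is supported in $\{\eta\le\rho\le2\}$, so its norms in $L^\infty$, $\cY_{\delta/2}$ and $\cY_{2\delta}$ are bounded in terms of $\eta$. By Lemma~\ref{lem:G}, $(\varphi,\psi,b)=\cG S'$ satisfies
\[
\rho^{-\delta}(\rho^2|\varphi|+|\psi|+\rho|b|)\le C(\eta)\min\{\rho^\delta,\rho^{-\delta/2}\}.
\]
This is less than $\eta$ outside a compact subset of $\R^4\setminus\{0\}$ that depends only on $\eta$. On that set, $\cG S'$ is uniformly small for small $T$, because the kernels are locally integrable and the support of $S'$ has measure $O(T)$.
\end{proof}

The linearization of \eqref{scaleinv} at $(\ub,\vb)$ takes the form $w=Kw$, where
\[
K=\cG\cB,\qquad\cB w=\big(-2\mu\ub\varphi,\ \ub b+\varphi\nabla\vb,\ \varphi\big).
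\]
By Lemma~\ref{lem:bar}, $\cB\colon\cX_\delta\to\cY_\delta$ is bounded. The operator $K$ is not small. It does, however, commute with dilations, and this suffices to find a right inverse of $I-K$ without any information on the stability of the two profiles.

\begin{lemma}\label{lem:R}
There are $\delta\in(0,\min\{\frac12,2\Lambda\})$ and a bounded causal linear operator $\cR$ on $\cX_\delta$ such that $(I-K)\cR=I$.
\end{lemma}

\begin{proof}
Let $K_\pm=\one_\pm K$ on $\one_\pm\cX_\delta$. We will show that $I-K_\pm$ has a bounded right inverse $\cR_\pm$ for all but countably many $\delta\in(0,1)$. Since $K$ is causal, the operator given by
\[
\cR h=w_-+w_+,\qquad w_-=\cR_-\one_-h,\qquad w_+=\cR_+\one_+(h+Kw_-)
\]
then has the desired properties.

Fix a sign and let $\Sigma=\{\rho=1,\ \pm t\ge0\}$, which is compact. We write points of the half-space as $(e^sx,e^{2s}t)$ with $s\in\R$ and $\theta=(x,t)\in\Sigma$. Lebesgue measure becomes $e^{5s}ds\,d\theta$ with a finite measure $d\theta$. Identifying $w$ with $(\rho^2\varphi,\psi,\rho b)$ and complexifying, we turn $\one_\pm\cX_\delta$ into $e^{\delta s}L^\infty(\R\times\Sigma;\Cx^5)$. By homogeneity, $K_\pm$ becomes a convolution in $s$,
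\[
(\sk*w)(s,\theta)=\int_\R\int_\Sigma\sk(s-s',\theta,\theta')\,w(s',\theta')\,d\theta'\,ds',
\]
whose matrix kernel is continuous outside $\{s=0,\ \theta=\theta'\}$. The norm of such an operator is at most
\[
[\sk]_\delta=\sup_{\theta\in\Sigma}\int_\R\int_\Sigma e^{-\delta s}|\sk(s,\theta,\theta')|\,d\theta'\,ds .
\]
The integrals in $[\sk]_\delta$ are the ones estimated in Lemma~\ref{lem:G}, for $\rho(z)=1$. By those estimates, the regions where $\rho(z')$ or $\rho(z-z')$ is small, or where $\rho(z')$ is large, contribute arbitrarily little, uniformly in $z\in\Sigma$ and locally uniformly in $\delta$. Cutting off these regions and mollifying in $s$, we obtain for every $\eta>0$ and every compact interval $I_0\subset(0,1)$ a decomposition
\begin{equation}\label{split}
\sk=\sk_0+\sk_1,\qquad\sup_{\delta\in I_0}[\sk_0]_\delta\le\eta,\qquad\sk_1\in C_c^\infty(\R;C(\Sigma\times\Sigma)).
\end{equation}

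For $0<\re\xi<1$ let $\hat\sk(\xi)$ be the integral operator on $\Sigma$ with kernel $\int_\R e^{-\xi s}\sk(s,\cdot,\cdot)\,ds$. With respect to the supremum norm, $\|\hat\sk(\xi)\|\le[\sk]_{\re\xi}$. The operators $\hat\sk_1(\xi)$ are compact on $C(\Sigma;\Cx^5)$ and entire in $\xi$, and they decay rapidly along vertical lines. By \eqref{split}, $\hat\sk$ hence is a holomorphic family of compact operators on $C(\Sigma;\Cx^5)$, which is bounded on closed substrips and tends to zero along vertical lines. By the analytic Fredholm theorem \cite[Thm.~VII.1.9]{kato}, $I-\hat\sk(\xi)$ is invertible outside a discrete set.

Let $\delta$ not be the real part of any point of this set, and fix \eqref{split} with $[\sk_0]_\delta\le\frac12$. On the line $\re\xi=\delta$, the function $(I-\hat\sk(\xi))^{-1}$ and its first two derivatives are bounded. We define
\[
\sm(s,\cdot,\theta')=\frac1{2\pi i}\int_{\re\xi=\delta}e^{\xi s}\,(I-\hat\sk(\xi))^{-1}\big[\hat\sk_1(\xi,\cdot,\theta')\big]\,d\xi .
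\]
This kernel is continuous, and two integrations by parts give $|\sm|\le Ce^{\delta s}(1+s^2)^{-1}$. Thus $[\sm]_\delta<\infty$. We have $\sm-\sk*\sm=\sk_1$, because after multiplication by $e^{-\delta s}$ both sides have the same Fourier transform. Denoting the convolutions with $\sm$ and $\sk_0$ by $K_\sm$ and $K_0$, we arrive at
\[
(I-K_\pm)(I+K_\sm)=I-K_0 .
\]
As $\|K_0\|\le\frac12$, the real part of $(I+K_\sm)(I-K_0)^{-1}$ is a bounded right inverse of $I-K_\pm$.
\end{proof}

We keep this $\delta$ fixed. The growing mode provides a solution of the homogeneous equation that vanishes for $t<0$.

\begin{lemma}\label{lem:kernel}
For $T>0$ let
\[
w_T=T^{\delta/2-\Lambda}\,\one_{\{0<t<2T\}}\big(t^{\Lambda-1}\Phi,\ t^\Lambda\Psi,\ t^{\Lambda-1/2}\nabla\Psi\big),
\]
where the profiles are evaluated at $x/\sqrt t$. After multiplying $(\Phi,\Psi)$ by a constant, we have $\|w_T\|_{\cX_\delta}=\frac12$ for all $T>0$. Moreover, $Kw_T=w_T$ in $\{t<2T\}$.
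\end{lemma}

\begin{proof}
The function whose supremum defines $\|w_T\|_{\cX_\delta}$ is the product of $(t/T)^{\Lambda-\delta/2}\one_{\{0<t<2T\}}$ and a rapidly decaying function of $x/\sqrt t$. Since $\delta<2\Lambda$, the norm is finite and independent of $T$. By \eqref{eigen}, $w_T$ solves \eqref{heat} with $S=\cB w_T$ for $0<t<2T$. Its first two components tend to zero in $L^1(\R^3)$ as $t\searrow0$. As $\cE_\tau(-z')=0$ for $t'>0$, Duhamel's formula gives $w_T=\cG\cB w_T$ for $0<t<2T$. For $t<0$ both sides vanish.
\end{proof}

\section{Bounded domains and lower order terms. A fixed point problem}\label{sec:glue}

After a translation we may assume that $x_0=0$. For the moment we also keep the singular time at $t=0$. Let $u^0,v^0\in C^\infty(\Ombar)$ be positive functions with vanishing normal derivatives. By Lemma~\ref{lem:bar} and since $k>0$, every sufficiently small $R\in(0,\frac13)$ satisfies
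\begin{equation}\label{Rsmall}
\overline{B_{2R}}\subset\Om,\qquad\rho^{\delta-2}\le\tfrac12\ub\quad\text{and}\quad\rho^\delta\le\vb\qquad\text{in }\{0<\rho\le3R\}.
\end{equation}
We fix such an $R$ and $\zeta\in C_c^\infty(B_{2R};[0,1])$ with $\zeta\equiv1$ on $B_R$ and $|\nabla\zeta|\le2/R$. For $0<2T\le R^2$ we put
\[
Q=\Om\times(-2T,2T),\qquad Q_0=B_R\times(-2T,2T).
\]
In this section, constants may depend on $u^0$, $v^0$ and $R$.

The unknowns are an inner part $w=(\varphi,\psi,b)\in\cX_\delta$ and an outer part $y=(y_1,y_2,y_3)\in L^\infty(Q;\R\times\R\times\R^3)$. From these we form
\begin{gather}
\hat u=\ub+\varphi,\qquad\hat v=\vb+\psi,\qquad\hat b=\nabla\vb+b,\nonumber\\
u=\zeta\hat u+y_1,\qquad v=\zeta\hat v+y_2,\qquad h=\zeta\hat b+\hat v\nabla\zeta+y_3;\label{assemble}
\end{gather}
eventually $h$ will be $\nabla v$. In the format of \eqref{heat}, the right-hand sides of \eqref{sys} and of the equations for $(\ub,\vb)$ are
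\[
S=(f,F,g)=(\kappa u-\mu u^2,\ uh,\ u-v),\qquad\bar S=(-\mu\ub^2,\ \ub\nabla\vb,\ \ub).
\]
We let
\[
\cN(w,y)=\one_{Q_0}\,(S-\bar S-\cB w),\qquad\hat S=(\hat f,\hat F,\hat g)=\bar S+\cB w+\cN(w,y),
\]
so that $\hat S=S$ in $Q_0$. The pair $(\hat u,\hat v)$ is meant to solve \eqref{heat} with right-hand side $\hat S$. What then remains for $y$ are the sources
\begin{equation}\label{outer}
\begin{gathered}
f^o=f-\zeta\hat f-\hat F\cdot\nabla\zeta-\hat u\Delta\zeta,\qquad F^o=F-\zeta\hat F-2\hat u\nabla\zeta,\\
g^o=g-\zeta\hat g+2\hat b\cdot\nabla\zeta+\hat v\Delta\zeta .
\end{gathered}
\end{equation}
Let $(e^{t\Delta})_{t\ge0}$ be the Neumann heat semigroup on $\Om$, and let $e^{t\Delta}\nabla\cdot{}$ denote the adjoint of $-\nabla e^{t\Delta}$. For $\lambda\in[0,1]$ we define $\Theta_\lambda(w,y)=(\tilde w,\tilde y)$ by
\begin{align*}
\tilde w&=\cR\cG\cN(w,y)+\lambda w_T,\\
\tilde y_1(t)&=e^{(t+2T)\Delta}u^0+\int_{-2T}^te^{(t-s)\Delta}(f^o-\nabla\cdot F^o)(s)\,ds,\\
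\tilde y_2(t)&=e^{(t+2T)\Delta/\tau}v^0+\frac1\tau\int_{-2T}^te^{(t-s)\Delta/\tau}g^o(s)\,ds,\qquad\tilde y_3=\nabla\tilde y_2 .
\end{align*}
With $y^0=(u^0,v^0,\nabla v^0)$ and $m_0=\frac12\min\{\min u^0,\min v^0\}$, we consider this map on the complete metric space
\[
\mathcal M=\big\{(w,y)\ \big|\ \|w\|_{\cX_\delta}\le1,\ \|y-y^0\|_{L^\infty(Q)}\le m_0\big\},
\]
equipped with the maximum of the two norms.

\begin{lemma}\label{lem:fix}
For all sufficiently small $T$, every $\Theta_\lambda$ maps $\mathcal M$ into itself and has a Lipschitz constant $L(T)\le\frac12$, where $L(T)\to0$ as $T\searrow0$. The fixed points $(w^\lambda,y^\lambda)$ coincide for $t<0$, and $\|y^\lambda-y^0\|_{L^\infty(Q)}\le C\sqrt T$ with $C$ independent of $T$.
\end{lemma}

\begin{proof}
In $Q_0$, the three components of $\cN(w,y)$ are
\[
\kappa u-2\mu\ub y_1-\mu(\varphi+y_1)^2,\qquad\ub y_3+y_1\nabla\vb+(\varphi+y_1)(b+y_3),\qquad y_1-\vb-\psi-y_2 .
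\]
For $(w,y)\in\mathcal M$ they are $O(\rho^{-2}+\rho^{2\delta-4})$, $O(\rho^{-2}+\rho^{2\delta-3})$ and $O(1+|\ln\rho|)$, respectively, and the same bounds hold for their Lipschitz constants. Because $\delta<\frac12$, $\cN\colon\mathcal M\to\cY_{2\delta}$ is bounded and Lipschitz continuous, uniformly in $T$. By Lemmata~\ref{lem:small} and \ref{lem:R}, the size and the Lipschitz constant of $\cR\cG\cN\colon\mathcal M\to\cX_\delta$ are at most $C\ell(T)$.

The sources \eqref{outer} vanish in $Q_0$. In $Q\setminus Q_0$ we have $\rho\ge R$, and there they are polynomials in $(w,y)$ with bounded coefficients. Hence they are bounded Lipschitz maps from $\mathcal M$ to $L^\infty(Q)$, uniformly in $T$. By \cite[Lemma~1.3]{win_agg} and duality, $\nabla e^{t\Delta}$ and $e^{t\Delta}\nabla\cdot{}$ have norm at most $Ct^{-1/2}$ on $L^\infty(\Om)$ for bounded $t$. Furthermore $e^{t\Delta}v^0-v^0=\int_0^te^{s\Delta}\Delta v^0\,ds$, and likewise for $u^0$. Therefore the size and the Lipschitz constant of $\tilde y-y^0$ are at most $C\sqrt T$.

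Since $\|\lambda w_T\|_{\cX_\delta}\le\frac12$, Banach's fixed point theorem applies for small $T$. The map $\Theta_0$ is causal, and $w_T=0$ for $t<0$. By induction, the restrictions of the iterates $\Theta_\lambda^n(0,y^0)$ to $\{t<0\}$ do not depend on $\lambda$, and so neither do those of their limits.
\end{proof}

We denote the functions \eqref{assemble} that belong to $(w^\lambda,y^\lambda)$ by $(u_\lambda,v_\lambda)$.

\begin{lemma}\label{lem:sol}
Each $(u,v)=(u_\lambda,v_\lambda)$ is a smooth positive solution of \eqref{sys:u}--\eqref{sys:b} in $(\Ombar\times[-T,T])\setminus\{0\}$. In this set, for some $C>0$,
\begin{equation}\label{bounds}
C^{-1}\le\rho^2u\le C,\qquad\frac{v}{1+|\ln\rho|}+\rho|\nabla v|+\rho^2\big(|D^2v|+|v_t|\big)+\rho^3|\nabla u|\le C .
\end{equation}
\end{lemma}

\begin{proof}
By Lemmata~\ref{lem:R} and \ref{lem:kernel}, the fixed point satisfies $w=\cG(\cB w+\cN(w,y))$ for $t<2T$. Lemmata~\ref{lem:G} and \ref{lem:bar} then show that in $Q\setminus\{0\}$
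\[
\hat u_t-\Delta\hat u=\hat f-\nabla\cdot\hat F,\qquad\tau\hat v_t-\Delta\hat v=\hat g,\qquad\hat b=\nabla\hat v .
\]
In particular $h=\nabla v$, and
\begin{align*}
(\partial_t-\Delta)(\zeta\hat u)&=\zeta\hat f+\hat F\cdot\nabla\zeta+\hat u\Delta\zeta-\nabla\cdot(\zeta\hat F+2\hat u\nabla\zeta),\\
(\tau\partial_t-\Delta)(\zeta\hat v)&=\zeta\hat g-2\hat b\cdot\nabla\zeta-\hat v\Delta\zeta .
\end{align*}
Adding the equations for $y_1$ and $y_2$, whose sources are \eqref{outer}, we obtain \eqref{sys:u} and \eqref{sys:v} in the sense of distributions in $Q\setminus\{0\}$. Near $\partial\Om$ we have $(u,v)=(y_1,y_2)$ and $F^o=u\nabla v$, so the conditions $\partial_\nu v=0$ and $(\nabla u-u\nabla v)\cdot\nu=0$ hold weakly.

From \eqref{Rsmall} and the definition of $\mathcal M$ we get $\frac12\zeta\ub+m_0\le u\le\frac32\zeta\ub+C$ and $v\ge m_0$, and the bounds on $u$, $v$ and $\nabla v$ in \eqref{bounds} follow. In particular these three functions are locally bounded away from the origin. Linear parabolic regularity theory \cite{LSU,lieberman} now gives H\"older continuity of $u$ and $\nabla v$, then of $\nabla u$, and then smoothness in $(\Ombar\times(-2T,2T))\setminus\{0\}$ by repeated use of Schauder estimates.

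For small $l>0$, the functions $l^2u(lx,l^2t)$ and $v(lx,l^2t)+2k\ln l$, and the gradient of the latter, are bounded in $\{\frac12<\rho<2\}$ independently of $l$. They solve \eqref{scaleinv} up to lower order terms with coefficients of size $O(l^2|\ln l|)$. The same interior estimates, applied to them, yield the remaining bounds in \eqref{bounds}.
\end{proof}

\begin{lemma}\label{lem:distinct}
If $T$ is sufficiently small, then $u_\lambda(\cdot,T)\neq u_{\lambda'}(\cdot,T)$ for all $\lambda\neq\lambda'$ in $[0,1]$.
\end{lemma}

\begin{proof}
We have $\Theta_\lambda=\Theta_0+\lambda(w_T,0)$ with $\|w_T\|_{\cX_\delta}=\frac12$ and $L(T)\le\frac12$. Hence the distance between the two fixed points is at most $|\lambda-\lambda'|$, and thus
\[
\big\|(w^\lambda,y^\lambda)-(w^{\lambda'},y^{\lambda'})-(\lambda-\lambda')(w_T,0)\big\|\le L(T)|\lambda-\lambda'| .
\]
Choose $x_*\in\R^3$ with $\Phi(x_*)\neq0$. For small $T$ the point $z_*=(\sqrt Tx_*,T)$ lies in $Q_0$, and there
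\[
|u_\lambda(z_*)-u_{\lambda'}(z_*)|\ge|\lambda-\lambda'|\Big(T^{\delta/2-1}|\Phi(x_*)|-L(T)\rho(z_*)^{\delta-2}-L(T)\Big).
\]
As $\rho(z_*)\ge\sqrt T$ and $T\le1$, the right-hand side is positive as soon as $2L(T)<|\Phi(x_*)|$.
\end{proof}

\section{Proof of Thm.~\ref{thm:main}: Global extension and density}\label{sec:proof}

For convex domains and $\tau=1$, global weak solvability is known from \cite{lan_ev}. We include the short argument for our setting, with the approximation used in \cite{win_damping,lan_smoothing}.

\begin{lemma}\label{lem:global}
If $\mu>0$, then \eqref{sys} has a global weak solution for all positive $u_0,v_0\in C^\infty(\Ombar)$.
\end{lemma}

\begin{proof}
For $\eps\in(0,1)$, replace the term $+u$ in \eqref{sys:v} by $+\frac u{1+\eps u}$. This term is bounded, and therefore so is $\nabla v$. The modified problem thus has a global classical solution $(u_\eps,v_\eps)$. The following bounds hold on bounded time intervals, independently of $\eps$.

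Integration of the first equation bounds $u_\eps$ in $L^\infty_tL^1_x\cap L^2_{t,x}$. Testing the second with $v_\eps-\Delta v_\eps$ then bounds $v_\eps$ in $L^\infty_tW^{1,2}_x\cap L^2_tW^{2,2}_x$. Next,
\[
\frac{\mathrm d}{\mathrm dt}\io u_\eps\ln u_\eps+\io\frac{|\nabla u_\eps|^2}{u_\eps}+\frac\mu2\io u_\eps^2\ln(1+u_\eps)\le\frac12\io u_\eps^2+\frac12\io|\Delta v_\eps|^2+C .
\]
Hence $(u_\eps^2)$ is equiintegrable and, by H\"older's inequality, $\nabla u_\eps$ is bounded in $L^{4/3}_{t,x}$. The first equation bounds $u_{\eps t}$ in $L^1_t(W^{3,2}_x)^*$. By the Aubin--Lions lemma and Vitali's theorem, $u_\eps$ converges strongly in $L^2_{loc}(\Ombar\times[0,\infty))$ along a sequence $\eps\searrow0$. Together with weak convergence of $v_\eps$, $\nabla v_\eps$ and $\nabla u_\eps$, this permits passage to the limit and yields \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main} and Cor.~\ref{cor}]
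We take $\mu_0$ from Lemma~\ref{lem:shrinker} and the functions $(u_\lambda,v_\lambda)$ on $\Ombar\times[-T,T]$ from Section~\ref{sec:glue}. By Lemmata~\ref{lem:fix} and \ref{lem:sol}, $(u_0,v_0)=(u_\lambda,v_\lambda)(\cdot,-T)$ is smooth, positive and independent of $\lambda$. We verify the assertions up to the time shift $t\mapsto t+T$.

Property (i) is contained in Lemma~\ref{lem:sol}. Since $\rho^{-m}$ is locally integrable in $\R^4$ for $m<5$, \eqref{bounds} gives the regularity required of a weak solution. To obtain \eqref{weak}, we multiply the test function by a cut-off function of $\rho/l$ that vanishes for $\rho<l$ and equals one for $\rho>2l$. The terms containing derivatives of the cut-off are $O(l^{-4})$ on a set of measure $O(l^5)$, and so they disappear as $l\to0$.

As $\rho\ge|x|$, (iii) follows from \eqref{bounds} by dominated convergence. In particular the solutions still coincide at the singular time. If two of them agreed at some time in $(0,T]$, they would agree at time $T$ by uniqueness of classical solutions (cf.~\cite[Lemma~3.1]{BBTW}). Lemma~\ref{lem:distinct} excludes this, and (ii) is proved. For (iv) we attach to $(u_\lambda,v_\lambda)$ the solution from Lemma~\ref{lem:global} that starts from $(u_\lambda,v_\lambda)(\cdot,T)$.

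Finally, the pairs $(u^0,v^0)$ admitted in Section~\ref{sec:glue} are dense among the nonnegative pairs in $L^p(\Om)\times W^{1,q}(\Om)$. By \eqref{assemble}, $\|w^\lambda\|_{\cX_\delta}\le1$ and Lemma~\ref{lem:fix}, for all $t\in[-T,T]$
\[
\|u_\lambda(\cdot,t)-u^0\|_{L^p(\Om)}+\|v_\lambda(\cdot,t)-v^0\|_{W^{1,q}(\Om)}
\le c_1\Big\|\frac1{|x|^2}\Big\|_{L^p(B_{2R})}+c_1\Big\|\frac{1+|\ln|x||}{|x|}\Big\|_{L^q(B_{2R})}+c_2\sqrt T ,
\]
where $c_1$ is independent of $R$ and $T$, and $c_2$ is independent of $T$. For $p<\frac32$ and $q<3$, the right-hand side becomes arbitrarily small if we choose first $R$ and then $T$ small. With $t=-T$ this gives the density statement of the theorem. With $t=0$, and together with (i)--(iii), it gives the corollary.
\end{proof}

It remains to justify the balance laws mentioned in Remark~\ref{rem}. By \eqref{bounds}, the mass and the free energy $\mathcal F=\io\big(u\ln u-uv+\frac12|\nabla v|^2+\frac12v^2\big)$ of each of our solutions are continuous at the singular time. Before and after it,
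\begin{align*}
\frac{\mathrm d}{\mathrm dt}\io u&=\io(\kappa u-\mu u^2),\\
\frac{\mathrm d\mathcal F}{\mathrm dt}&=-\tau\io v_t^2-\io u|\nabla(\ln u-v)|^2+\io(\kappa u-\mu u^2)(1+\ln u-v).
\end{align*}
All integrands on the right are $O(\rho^{-4}(1+|\ln\rho|))$ and hence integrable in space-time. Both identities therefore hold in integrated form on the whole interval $[0,2T]$ of Theorem~\ref{thm:main}.

\end{document}
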